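\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}\newcommand{\CC}{\mathbb C}\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cX}{\mathcal X}
\newcommand{\bw}{\mathbf w}
\DeclareMathOperator{\Newt}{Newt}\DeclareMathOperator{\ord}{ord}
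\DeclareMathOperator{\val}{val}\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\conv}{conv}\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{The KSBA moduli space of log Calabi--Yau pairs with a toric model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hacking--Keel--Yu conjecture for log Calabi--Yau pairs with a toric model, in every dimension: the KSBA compactification of their moduli space is a finite image of a projective toric variety. For threefolds, it suffices that a very general pair be crepant birational to a toric pair. This extends the theorem of Alexeev--Arg\"uz--Bousseau for surfaces. The proof uses residues of logarithmic forms, deformation theory and flops.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context and overview}
A \emph{log Calabi--Yau pair} is a complex projective log canonical pair $(X,E)$ with $E$ reduced and $K_X+E\sim0$. It has a volume form with divisor $-E$. A birational map between such pairs is \emph{crepant} if it preserves the volume forms up to a scalar. We call the pair \emph{smooth} if $X$ is smooth and $E$ has simple normal crossings.

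Let $Q$ be a connected component of the moduli space of triples $(X,E,\Theta)$, where $(X,E)$ is a smooth log Calabi--Yau pair with a $0$-stratum and $\Theta$ is an effective ample divisor containing no $0$-stratum. For $0<\epsilon\ll1$ the pair $(X,E+\epsilon\Theta)$ is stable. Let $\overline Q$ be the closure of $Q$ in the coarse KSBA moduli space of stable pairs. Hacking--Keel--Yu conjectured that $Q$ is unirational, and more precisely that a complete toric variety maps finitely onto $\overline Q$ \cite[Conjectures 1.1 and 1.2]{HKY}. For toric pairs this follows from \cite{Al}. Alexeev--Arg\"uz--Bousseau proved it for all surfaces \cite{AAB}.

Their starting point is that every such surface has a toric model \cite{GHK1}. This notion makes sense in any dimension. A \emph{corner blow-up} of a smooth pair is the blow-up of a stratum, with the preimage of $E$ as new boundary. An \emph{interior blow-up} has as center a smooth divisor in a component of $E$, transverse to the strata of that component. Its new boundary is the strict transform of $E$. A \emph{toric blow-up} is a pair obtained from a smooth projective toric pair by a sequence of interior blow-ups. A smooth pair \emph{has a toric model} if some sequence of corner blow-ups turns it into a toric blow-up. No positivity or general position is required of the centers. Examples include the pairs of \cite{AG} and the compactifications of cluster varieties obtained by the blow-ups of \cite{GHK3}.

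\begin{mainthm}\label{thmA}
Assume one of the following.
\begin{itemize}
\item[i)] Some member of $Q$ has a toric model. The dimension is arbitrary.
\item[ii)] The members of $Q$ are threefolds, and a very general one is crepant birational to a toric pair.
\end{itemize}
Then there is a finite surjective morphism from a projective toric variety to $\overline Q$. In particular, $Q$ is unirational.
\end{mainthm}

Singular pairs are covered as well.

\begin{mainthm}\label{thmB}
Let $(X',E')\to(X,E)$ be a crepant birational morphism from a toric blow-up to a log Calabi--Yau pair with rational singularities. Let $\Theta$ be an effective ample Cartier divisor on $X$ containing no log canonical center. Every small deformation of $(X',E')$ blows down to a deformation $(X_t,E_t,L_t)$ of $(X,E,\cO(\Theta))$. The closure of the locus of stable pairs $(X_t,E_t+\epsilon\Theta_t)$, with $\Theta_t\in|L_t|$, is a finite image of a projective toric variety.
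\end{mainthm}

In dimension two, this recovers the existence of the toric cover in \cite[Theorem A]{AAB}. Unlike \cite{AAB}, we do not identify its fan with the secondary fan of a mirror. We also do not settle the full conjecture, since from dimension three on there are pairs with no toric model \cite{Ka}.

\subsection{Motivation from the toric case}
For a toric pair, $\Theta$ has an equation $\sum a_mz^m=0$. The stable limit of a one-parameter family is determined by the orders and leading coefficients of the $a_m$, so a toric variety compactifies the moduli space. Two difficulties arise for a toric blow-up.

First, the centers move, and we need a replacement for the monomial basis that is controlled under all their degenerations.

Second, the centers cannot move freely. A center may exist only when the earlier ones are in special position, as happens for a $(-2)$-curve in a boundary surface. For threefolds these conditions are monomial. In higher dimension they also constrain the moduli of positive-dimensional subvarieties. We show that such conditions define the fixed locus of a group of automorphisms, and that this group acts monomially in suitable coordinates.

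\subsection{Outline of the paper}
In \S\ref{sec:theta} we call a family of toric blow-ups over a torus \emph{tame} if the Newton polytopes of the equations of its centers have no edge in the direction of the base. We prove in Theorem \ref{thm:theta} that every line bundle on a tame family has a valuatively independent basis of sections with the same property. In \S\ref{sec:limits} we deduce that the stable limits in a tame family are parametrized by a toric variety. In \S\ref{sec:flops} we attach a flop of the family to each divisor which obstructs a deformation. These flops are used in \S\ref{sec:param} to prove the following.

\begin{mainthm}\label{thmC}
Every component of the parameter space of toric blow-ups is dominated by a tame family.
\end{mainthm}

Theorems \ref{thmA} and \ref{thmB} are deduced in \S\ref{sec:HKY}.

\subsection{Related work}
The proofs in \cite{HKY,AAB} build the universal family from curve counts on a mirror. We use no mirror, but we take from these papers the idea that the coefficients of $\Theta$ in a basis of theta functions should be torus coordinates.

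Valuative independence of theta functions is proved in \cite{Ma} for surfaces and in \cite{CMMM} for cluster varieties. Blum--Liu \cite{BL} use the minimal model program to construct valuatively independent bases for polarized log Calabi--Yau pairs and their one-parameter degenerations. We need a single basis that works for all degenerations in a family, also for line bundles that are not ample, and we construct it by residues.

The period computation in \S\ref{sec:levels} is that of \cite{GHK2}. The reflection attached to a ruled surface in a Calabi--Yau threefold goes back to Wilson \cite{Wi}. Its action on the deformation space and its fixed locus are described in \cite{Sz,Lu}. Proposition \ref{prop:flop} adapts this construction to higher dimension.

\section{Tame families and theta bases}\label{sec:theta}

After defining tame families in \S\ref{sec:tame}, we construct bases of sections on them in \S\ref{sec:bases}.

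\subsection{Tame families}\label{sec:tame}
Let $B$ and $T$ be tori with character lattices $\Lambda$ and $M$. A \emph{weight} is an element $\nu=(w,v)$ of $\Hom(\Lambda\oplus M,\RR)$. It defines a valuation: for $f\in\CC[B\times T]$, the value $\nu(f)$ is the minimum of $\nu$ on the Newton polytope $\Newt(f)$. A weight is \emph{generic} if it is injective. It then selects a vertex of $\Newt(f)$, the \emph{leading exponent} of $f$.

By a valued field we mean a field $\KK\supset\CC$ with a real valuation $\val$ trivial on $\CC$. A point $b\in B(\KK)$ has a valuation $\val(b)\in\Hom(\Lambda,\RR)$. For $v\in\Hom(M,\RR)$ and $c_m\in\KK$, put $v(\sum c_mz^m)=\min(\val c_m+v(m))$.

\begin{definition}
A nonzero $f\in\CC[B\times T]$ is \emph{tame} if no edge of $\Newt(f)$ is parallel to $\Lambda_\RR$.
\end{definition}

Products, factors and initial forms of tame polynomials are tame. If a tame $f$ is viewed as a Laurent polynomial on $T$, its coefficients at the vertices are units of $\CC[B]$.

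\begin{lemma}\label{lem:tame}
A nonzero $f$ is tame if and only if, for all valued fields and all $b\in B(\KK)$, the function $v\mapsto v(f(b))$ depends only on $w=\val(b)$. In that case $v(f(b))=(w,v)(f)$.
\end{lemma}

\begin{proof}
For $v$ outside finitely many affine hyperplanes, the face of $\Newt(f)$ selected by $(w,v)$ projects to a point of $M$. If $f$ is tame, this face is a vertex. This gives the formula for such $v$, and for all $v$ by continuity.

Conversely, let an integral weight $(w,v)$ select an edge parallel to $\Lambda_\RR$. The initial form is $z^mg$, where $g\in\CC[B]$ is not a unit. For $b=t^wb_0\in B(\CC(\!(t)\!))$, the value $v(f(b))$ depends on whether $g(b_0)=0$.
\end{proof}

Let $X_0$ be a smooth projective toric variety with torus $T$. Let $\cX\to B^\circ\times X_0$ be a family of toric blow-ups over a dense open set $B^\circ\subset B$. Each center $\Gamma_j$ lies in the strict transform of a toric divisor $B^\circ\times D_\rho$. Its pushforward $\overline\Gamma_j$ to that divisor is defined by a Laurent polynomial $f_j$ with exponents in $\Lambda\oplus(\rho^\perp\cap M)$. We call $f_j$ an \emph{equation} of $\Gamma_j$.

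\begin{definition}
The family is \emph{tame} if all the centers have tame equations.
\end{definition}

Assume this, and put $F=\prod f_j$. Every exceptional divisor $Z$ of $\cX\to B^\circ\times X_0$ satisfies
\begin{equation}\label{eq:cancel}
\ord_ZF>\min\{\ord_Zz^m : m\in\Newt(F)\cap(\Lambda\oplus M)\}.
\end{equation}
Indeed, a center that is exceptional in its boundary component lies in an earlier exceptional divisor. By induction, $Z$ maps into some $\overline\Gamma_j$. The blow-ups are isomorphisms near the fixed points of $X_0$, so $\overline\Gamma_j$ avoids these points. It is therefore locally defined by $f_j/z^m$, where $z^m$ is a monomial of $f_j$ dividing all the others. Thus $\ord_Zf_j>\ord_Zz^m$, which gives \eqref{eq:cancel}. Note also that the invariant volume form $\Omega$ of $B\times T$ has order $0$ along $Z$.

\subsection{Theta bases}\label{sec:bases}
We use the following fact from mixed Hodge theory. Let $D$ be a simple normal crossing divisor on a smooth projective variety $Y$ of dimension $N$. A \emph{residue datum} assigns a number to each $0$-stratum with an ordering of its branches, alternating in the ordering. It is \emph{balanced} along a $1$-stratum $C$ if its values at the $0$-strata on $C$ add up to zero, the branches containing $C$ being listed first in a fixed order.

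The periods of a holomorphic $N$-form on $Y\setminus D$ over the small tori around the $0$-strata are balanced along every $1$-stratum. Conversely, \emph{a datum balanced along every $1$-stratum consists of the residues of a section of $\omega_Y(D)$}. Indeed, the balanced data form $\mathrm{Gr}^W_{2N}H^N(Y\setminus D)$, and $H^0(\omega_Y(D))=F^NH^N(Y\setminus D)$ surjects onto this space \cite[\S3.2]{De}.

Let $\cL$ be a line bundle on the generic fiber $X_\eta$ of a tame family. Represent it by a divisor supported on the boundary and the exceptional divisors. Its sections are then Laurent polynomials on $T$ over $\CC(B)$. Let $V$ be the $\CC[B]$-module of sections lying in $\CC[B\times T]$. It is defined by conditions $\ord_Zf\geq n_Z$ for the exceptional divisors $Z$, and by lower bounds for finitely many weights $(0,v)$.

\begin{theorem}\label{thm:theta}
The module $V$ has a basis $\theta_1,\dots,\theta_k$ of tame polynomials such that, for every generic weight, the leading exponents of the $\theta_i$ have distinct images in $M$.
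\end{theorem}

We call such a basis a \emph{theta basis}.

\begin{proof}
Let $0\ne\theta\in V$, and let $W$ be a smooth projective toric variety with torus $B\times T$. Let $\Sigma\subset W$ be the union of the closure of $\{\theta=0\}$ and the centers of the divisors $Z$. Choose a projective log resolution $Y\to W$ which is an isomorphism outside $\Sigma$ and on which all the $Z$ appear. Let $D^+$ be the preimage of $\partial W\cup\Sigma$. Obtain $D$ from $D^+$ by removing the $Z$ with $\ord_Z\theta=n_Z$. A logarithmic form has at most a simple pole along any divisor over $Y$, and $\Omega$ has a simple pole along every toric divisor. Hence
\begin{equation}\label{eq:mult}
u\Omega\in H^0(\omega_Y(D))\quad\Longrightarrow\quad u\theta\in V\ \text{ and }\ \Newt(u\theta)\subset\Newt(\theta).
\end{equation}

\smallskip
STEP I. \emph{Let $h_1,h_2\in V$ be nonzero and let $P=\conv(\Newt(h_1)\cup\Newt(h_2))$. There is $h_3\in V$ with $\Newt(h_3)\subset P$ such that a vertex of $P$ lies in $\Newt(h_3)$ if and only if it lies in both $\Newt(h_1)$ and $\Newt(h_2)$.}

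Let $\theta$ be a general linear combination of $h_1$ and $h_2$, so that $\Newt(\theta)=P$. Let the fan of $W$ refine the normal fan of $\Newt(F\theta)$. By \eqref{eq:cancel}, $\Sigma$ contains no fixed point of $W$. The function $u_0=h_1h_2/\theta^2$ is regular on $Y\setminus D$ and at these fixed points. Choose $u\Omega\in H^0(\omega_Y(D))$ with the same periods over the small tori as $u_0\Omega$. Then $u=u_0$ at every fixed point of $W$, and $h_3=u\theta$ is as required.

\smallskip
STEP II. Fix a generic weight $\nu$. Call $\theta\in V$ \emph{minimal} if its Newton polytope is minimal for inclusion among elements of $V$ with the same leading exponent.

We claim that then $\Newt(\theta)\subset\Newt(h)$ for every $h\in V$ with that leading exponent. Otherwise, take a counterexample for which $P=\conv(\Newt(\theta)\cup\Newt(h))$ is minimal. Then $P$ differs from both polytopes, so it has a vertex outside $\Newt(h)$ and a vertex outside $\Newt(\theta)$. Step I removes both vertices and keeps the leading exponent. This gives a counterexample with smaller $P$.

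Minimality does not depend on $\nu$. Indeed, suppose that $\theta$ is minimal for $\nu$, and that $h\in V$ has $\Newt(h)\subsetneq\Newt(\theta)$ and the same leading exponent as $\theta$ for another weight $\nu'$. Then $\Newt(h)$ omits the $\nu$-leading exponent of $\theta$. A suitable $\theta-ch$ keeps that exponent and loses the $\nu'$-leading one, a contradiction.

Choose a minimal element $\theta_i$ for each Newton polytope of a minimal element, up to translation by $\Lambda$. By the claim, their leading exponents for any generic weight are distinct modulo $\Lambda$. So they are linearly independent over $\CC[B]$, and finite in number. They generate $V$, because subtracting a minimal element with the same leading term shrinks the Newton polytope.

\smallskip
STEP III. \emph{A minimal $\theta$ is tame.}

Suppose that $\Newt(\theta)$ has an edge parallel to a primitive character $s$ of $B$. Complete $s$ to coordinates $s,z_1,\dots,z_{N-1}$ on $B\times T$. Take $W=\PP^1\times W'$, where the fan of $W'$ refines the normal fan of the projection of $\Newt(F\theta)$. For a fixed point $p\in W'$, put $C_p=\CC^\star\times\{p\}$. Since $F$ is tame, \eqref{eq:cancel} shows that the center of no $Z$ meets a curve $C_p$. For some $p_0$, the initial form of $\theta$ along $C_{p_0}$ is $z^mg(s)$, where $g$ has a root $c\in\CC^\star$. Consider
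\[
\omega=d\log\theta\wedge d\log z_1\wedge\dots\wedge d\log z_{N-1}\in H^0(\omega_Y(D^+)).
\]
Let $y$ be a $0$-stratum of $D^+$ with $s(y)=c$. If $y$ does not lie over a fixed point of $W'$, then a nontrivial monomial in the $z_i$ is a unit at $y$, and the residue $r_y$ of $\omega$ vanishes. If it does, then $y$ lies on no $Z$, so it is a $0$-stratum of $D$. Therefore the $r_y$ are balanced along each $1$-stratum of $D$ contained in $\{s=c\}$.

Pull $(Y,D)$ back to the double cover $t^2=(s-c_1)(s-c_2)$ of $\PP^1$, with $c_1,c_2$ general. Assign $r_y/t$ to the two points over each such $y$, and zero to all other $0$-strata. A $1$-stratum dominating $\PP^1$ has connected preimage, along which these values cancel in pairs. So this datum is balanced, and it is realized by an anti-invariant logarithmic form. The product of this form with $t$ descends to a section $u\Omega$ of $\omega_Y(D)$ over $\{s\ne\infty\}$, with the residues $r_y$ over $c$. As in \eqref{eq:mult}, we have $u\theta\in V$, and $\nu(u)\geq0$ for every weight with $\nu(s)=0$.

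Thus $h=g\cdot u|_{C_{p_0}}$ is a Laurent polynomial in $s$. Along the strict transform of $C_{p_0}$, the forms $\omega$ and $u\Omega$ have residues $d\log g$ and $(h/g)\,d\log s$, up to a common sign. The first has a pole over $c$. That point is therefore a $0$-stratum, and the second has the same nonzero residue there. Hence $g'=\gcd(g,h)$ is a proper divisor of $g$.

A $\CC[s^{\pm1}]$-linear combination $\theta'$ of $\theta$ and $u\theta$ has initial form $z^mg'$ along $C_{p_0}$. Multiply it by a power of $s$ so that $g$ and $g'$ have the same lowest degree. Then $\theta$ and $\theta'$ have the same leading exponent for a suitable generic weight. Step II gives $\Newt(\theta)\subset\Newt(\theta')$, so $\Newt(g)\subset\Newt(g')$. This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:theta}
For $b\in B(\KK)$ with $\val(b)=w$, and for $a_i\in\KK$, we have
\begin{equation}\label{eq:indep}
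v\Big(\sum_i a_i\theta_i(b)\Big)=\min_i\big(\val a_i+(w,v)(\theta_i)\big).
\end{equation}
In particular, $\sum a_i\theta_i$ is tame over $B\times(\CC^\star)^k$. The sections vanishing to a given order along a toric valuation are spanned by a subset of the basis.
\end{corollary}

\begin{proof}
For general $v$, the weight $(w,v)$ selects a vertex of each $\Newt(\theta_i)$. These vertices have distinct images in $M$, so nothing cancels. The formula follows by continuity, and it implies the other statements.
\end{proof}

\section{Stable limits in tame families}\label{sec:limits}

In this section we turn theta bases into a toric cover. We take $\epsilon$ small in terms of the dimension and the volume of $\Theta$. By \cite{KX} and \cite[Theorem 1.7]{Bi}, the closure of a locus of stable pairs $(X,E+\epsilon\Theta)$ with $K_X+E\sim0$ is then projective and independent of $\epsilon$. In the limiting stable families, $K+E$ is $\QQ$-Cartier and relatively numerically trivial, and $\Theta$ is $\QQ$-Cartier and relatively ample.

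\begin{theorem}\label{thm:cover}
Let $\cX'\to B^\circ$ be a tame family of toric blow-ups. Let $(\cX,\cE,\cL)\to B^\circ$ be a family of polarized log Calabi--Yau pairs. Assume that there is a crepant birational map $X'_\eta\dashrightarrow X_\eta$ whose inverse contracts no divisor, and that a general $\Theta\in|L_b|$ contains no log canonical center. Let $\cM$ be the closure of the locus of pairs $(X_b,E_b+\epsilon\Theta)$ with $b$ and $\Theta$ general. Then a projective toric variety maps finitely onto $\cM$.
\end{theorem}

\begin{proof}
The sections of $\cL^j$ on $X_\eta$ are the sections of a line bundle on $X'_\eta$. So they have a theta basis $(\theta_{j,q})_q$. Put $\vartheta=\sum a_q\theta_{1,q}$ and $B'=B\times(\CC^\star)^k$. The divisor $\Theta$ of $\vartheta$ defines a dominant rational map $B'\dashrightarrow\cM$.

The family extends to a stable family over some projective variety generically finite over $B'$. Choose $m$ such that, on this family:
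\begin{itemize}
\item $m\Theta$ is Cartier and relatively very ample, and its multiples have no higher cohomology on the fibers;
\item each fiber is cut out by quadrics;
\item each component of $\cE$ is cut out by sections of $m\Theta$.
\end{itemize}

Let $(C,0)$ be a smooth pointed curve with local parameter $t$. Map $C\setminus\{0\}$ to a sufficiently small dense open subset of $B'$, with valuation $w$ at $0$. After a finite base change we have the stable extension $(\cX_C,\cE+\epsilon\Theta)$, with central fiber $X_0$.

The divisor of $d\log z_1\wedge\dots\wedge d\log z_n\wedge d\log t$ on $\cX_C$ is $-\cE-X_0$ plus a numerically trivial vertical divisor. The latter is a multiple $aX_0$. Both $(\cX_C,\cE+X_0)$ and the trivial toric family, with its central fiber added to the boundary, are log canonical and have a log canonical place over $0$. Hence $a=0$, and the two pairs have the same log canonical places. Those over $0$ are the valuations $v\in\Hom(M,\QQ)$ of \S\ref{sec:tame}. They include the components of $X_0$, and none has its center in $\Theta$. For $j=m,2m$ we obtain, over the local ring of $0$,
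\[
H^0(\cX_C,j\Theta)=\{h/\vartheta^j : h\text{ a section of }\cL^j,\ v(h)\geq j\,v(\vartheta)\text{ for all }v\}.
\]
By \eqref{eq:indep}, the section $h=\sum c_q\theta_{j,q}$ satisfies this condition if and only if, for every $q$,
\[
\val c_q\geq\mu_{j,q}(w):=\sup_v\big(j\,(w,v)(\vartheta)-(w,v)(\theta_{j,q})\big).
\]
We have $\mu_{j,q}(0)=0$, since a general $\Theta$ contains no log canonical center. So $\mu_{j,q}$ is finite, continuous and rational piecewise linear.

Choose a projective fan on whose cones all the $\mu_{j,q}$, $j=m,2m$, are linear. Replacing $B'$ by an isogenous torus, we may assume that $\mu_{j,q}$ is given on each cone $\tau$ by a character $\chi_{j,q,\tau}$. Let $\overline B'$ be the resulting toric variety. For every curve as above with $0$ mapping to the chart $U_\tau$, the functions
\[
e_{j,q}=\chi_{j,q,\tau}\,\theta_{j,q}/\vartheta^j
\]
restrict to a basis of $H^0(\cX_C,j\Theta)$.

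Expand the products $e_{m,q}e_{m,q'}$ in the $e_{2m,r}$, and expand $1$ in the $e_{m,q}$. The coefficients are rational functions on $B'$ that are regular along all these curves. They are therefore regular on $U_\tau$. Their values at the image of $0$ determine the quadrics through $X_0$ and the divisor $m\Theta_0$. The limit of each component of $\cE$ is cut out by a fixed subset of the $e_{m,q}$, by Corollary \ref{cor:theta}.

So the stable limit depends only on the image of $0$ in $\overline B'$. By Zariski's main theorem, $\overline B'\dashrightarrow\cM$ is a morphism. Its Stein factorization is the contraction defined by a nef line bundle on $\overline B'$, and is therefore a projective toric variety.
\end{proof}

\section{Flops along obstructed divisors}\label{sec:flops}

In \S\ref{sec:defflop} we show that flops away from the boundary extend to families. In \S\ref{sec:obstructed} we apply this to a divisor that fails to deform. Throughout, $(A,a_0)$ is a smooth pointed variety, which we shrink freely.

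\subsection{Deforming contractions and flops}\label{sec:defflop}
Let $(\cS,\partial)\to A$ be a flat projective family of log Calabi--Yau pairs which, near $\partial$, is a family of smooth pairs. Call it \emph{admissible} if its central fiber $S$ is $\QQ$-factorial and terminal, and every class in $N^1(S)_\QQ$ extends to $\cS$.

\begin{lemma}\label{lem:deform}
Let $\cS$ be admissible. Let $\varphi\colon S\to\overline S$ be a birational morphism to a projective variety with rational singularities.
\begin{itemize}
\item[i)] The morphism $\varphi$ extends to a morphism $\cS\to\overline\cS$ of flat families. A line bundle on $\overline S$ extends if its pullback does.
\item[ii)] Suppose that $\varphi$ is an isomorphism near the boundary. Let $\cS^+\to\overline\cS$ be a small projective morphism with $\cS^+$ normal. Then $\cS^+$ is flat over $A$. Its central fiber $S^+$ is normal, birational and crepant over $\overline S$, and every divisor on $S^+$ is a divisor on $S$.
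\item[iii)] A flop of $S$ away from the boundary extends to an isomorphism in codimension one from $\cS$ to an admissible family.
\end{itemize}
\end{lemma}

\begin{proof}
i) High multiples of the pullback of an ample divisor have no higher cohomology. Their sections therefore extend, and they define $\overline\cS$. The statement on line bundles follows by writing a line bundle as a difference of very ample ones.

ii) We work away from the boundary, where $\overline S$ is canonical and Gorenstein. Let $H_i$ be the pullbacks of the coordinate hyperplanes of $A$. By inversion of adjunction, $(\overline\cS,\sum H_i)$ is log canonical and $\overline S$ is a minimal log canonical center. The pair $(\cS^+,\sum H_i)$ is crepant over it. Each component of $\bigcap H_i$ in $\cS^+$ is a log canonical center, so it dominates $\overline S$. Hence the central fiber is irreducible. Being a minimal center, its reduction is normal \cite[Chapter 7]{Ko2}. As $\cS^+$ is Cohen--Macaulay, it is flat over $A$ and the fiber is reduced. By adjunction, $S^+$ is crepant over $\overline S$. Finally, all crepant divisors over $\overline S$ appear on the terminal variety $S$.

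iii) Let $\varphi$ be the flopping contraction. Then $\cS\to\overline\cS$ is small. Take a divisor on $\cS$ negative on the contracted curves, and let $\cS^+$ be its ample model over $\overline\cS$ \cite{BCHM}. By ii), $S^+\to\overline S$ is small, so it is the flop. The space $N^1(S^+)_\QQ$ is spanned by this divisor and by classes from $\overline S$, and all of these extend.
\end{proof}

\subsection{Obstructed divisors}\label{sec:obstructed}
Now let $S$ be smooth and rational, of dimension $e\geq3$. Let $\iota\colon\delta\hookrightarrow S$ be a smooth connected divisor disjoint from $\partial$. Its normal bundle is $K_\delta$, and the obstruction to deforming it to first order is a linear map $\ob\colon T_{a_0}A\to H^1(\delta,K_\delta)$. If the boundary is constant along a tangent vector $\xi$, then the Kodaira--Spencer class $\kappa(\xi)$ lies in $H^1(T_S(-\partial))=H^{e-1,1}(S)$, and $\ob(\xi)=\iota^*\kappa(\xi)$.

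\begin{proposition}\label{prop:flop}
Suppose that $\ob(\xi)\ne0$ for such a $\xi$. Then there are a curve $c\subset\delta$ with $\delta\cdot c=-2$, an admissible family $\cS'\to A$ with central fiber $S$, and a birational map $\psi\colon\cS\dashrightarrow\cS'$ over $A$, with the following properties.
\begin{itemize}
\item[i)] The map $\psi$ is an isomorphism in codimension one and near $S\setminus\delta$, and it induces the identity of $S$.
\item[ii)] If a divisor on $\cS$ restricts to the class $L$ on $S$, then its transform on $\cS'$ restricts to $L+(L\cdot c)\delta$.
\item[iii)] The obstruction map of $\cS'$ is $-\ob$.
\item[iv)] If $\delta$ deforms over a smooth germ $(P,a_0)\subset A$, then $\psi$ induces an isomorphism of the families over $P$.
\end{itemize}
\end{proposition}

\begin{proof}
STEP I. \emph{The divisor is ruled.} By Poincar\'e duality there is $\eta\in H^0(\Omega_\delta^{e-2})$ with $\iota_*\eta\ne0$ in $H^{e-1,1}(S)$. This class is primitive, since $H^{e,2}(S)=0$. Put $\varepsilon=(-1)^{(e-2)(e-3)/2}\,i^{e-2}$, so that $\varepsilon\eta\wedge\bar\eta$ is a closed positive form. The Hodge--Riemann relations give
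\[
\int_\delta c_1(K_\delta)\wedge\varepsilon\eta\wedge\bar\eta=\varepsilon\int_S\iota_*\eta\wedge\overline{\iota_*\eta}<0.
\]
So $K_\delta$ is not pseudo-effective, and $\delta$ is uniruled \cite{BDPP}. The form $\eta$ descends to the base $Z$ of the maximal rationally connected fibration of $\delta$. Hence $Z$ has dimension $e-2$ and is not uniruled. A general fiber $c\cong\PP^1$ satisfies $\delta\cdot c=K_\delta\cdot c=-2$.

\smallskip
STEP II. \emph{Contracting it.} Run the minimal model program with scaling for $K_S+\partial+\frac12\delta\sim_\QQ\frac12\delta$. As $\delta$ is covered by curves on which it is negative, it is contracted after finitely many steps \cite{BCHM}. All steps are isomorphisms on $S\setminus\delta$. We get a sequence of flops $S\dashrightarrow S_1$ and a divisorial contraction $S_1\to\overline S$.

The exceptional loci of the flops are uniruled of dimension at most $e-2$. They cannot dominate $Z$, so they miss a general $c$. The curve $c$ is the only rational curve through a very general point of $\delta$, so the last step contracts it. By Lemma \ref{lem:deform}, these maps extend to $\cS\dashrightarrow\cS_1\to\overline\cS$.

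\smallskip
STEP III. \emph{Flopping it.} Near the image of a general $c$, the variety $\overline S$ is the product of an $A_1$ singularity and a polydisc with coordinates $t$. The map $\cS_1\to\overline\cS$ is a simultaneous resolution there. So $\overline\cS$ has an equation
\[
xy=z^2-\ell(t,a)^2,\qquad\ell(t,a_0)=0,
\]
and $\cS_1$ is the pullback by $\ell$ of one small resolution of $xy=z^2-\ell^2$ \cite{Ar}.

The restriction of $H^1(\delta,K_\delta)$ to this chart is injective. To see this, resolve $\delta\dashrightarrow Z$ by a morphism $p$. Then $p_*\omega=0$, and $R^1p_*\omega$ is torsion-free \cite{Ko1}. On the chart, $\ob(\xi)$ depends linearly on $\partial_\xi\ell$. Hence $\ell\not\equiv0$. It follows that $\cS_1\to\overline\cS$ is small, as an exceptional divisor would contain $\delta$ and so meet the chart.

Let $\cS_1^+$ be the ample model over $\overline\cS$ of a divisor class extending $\delta$. On the chart it is the other small resolution, obtained by replacing $\ell$ with $-\ell$. Together with Lemma \ref{lem:deform} ii), this shows that its central fiber $S_1^+$ is isomorphic to $S_1$ in codimension one. The flop changes the sign of degrees on $c$, so it replaces a restriction $L$ by $L+(L\cdot c)\delta$. In particular, $-\delta$ is ample over $\overline S$ on both $S_1$ and $S_1^+$, so $S_1^+=S_1$. As before, $\cS_1^+$ is admissible.

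Now extend the inverse flops $S_1\dashrightarrow S$ by Lemma \ref{lem:deform}. This gives $\cS'$ and $\psi$, satisfying i) and ii). The change of sign of $\ell$ gives iii).

\smallskip
STEP IV. \emph{Proof of iv).} Let $\Delta\subset\cS_P$ be the deformation of $\delta$. The induced map $\psi_P$ is crepant between smooth families and is an isomorphism near the boundary. So it is an isomorphism in codimension one. It is also an isomorphism near $c$, because $\ell$ vanishes over $P$.

Let $H$ and $H'$ extend the same ample class of $S$ to $\cS$ and $\cS'$. By ii), the class $\psi_P^*H'-H$ is a combination of $\Delta$ and of divisors of $\cS_P$ along which $\psi$ is not an isomorphism. Such a divisor restricts to a positive multiple of $\delta$. It is negative on the deformations of $c$, so it equals $\Delta$. Thus $\psi_P^*H'-H$ is a multiple of $\Delta$. It has degree zero on $c$, so it vanishes, and $\psi_P$ is an isomorphism.
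\end{proof}

\section{The parameter space of toric blow-ups}\label{sec:param}

In this section we prove Theorem \ref{thmC}. We construct the centers one skeleton at a time, starting from their intersections with the $1$-strata.

\subsection{Faces}
Let $X=X_r\to\dots\to X_0$ be a toric blow-up of dimension $n$, with boundary $E$ and connected centers $\Gamma_j\subset D_j\subset X_{j-1}$. The strata of each $X_j$ correspond to those of $X_0$. A \emph{face of level $d$} is a connected component $\gamma$ of $\Gamma_j\cap S$, where $S=S_\gamma$ is a $d$-dimensional stratum of $D_j$. The faces of level $n-1$ are the centers. A stratum of dimension $d+1$ is itself a toric blow-up, whose centers are faces of level $d$. Every face occurs in this way.

Define schemes $\cH_d$ inductively, with $\cH_0$ a point. Over $\cH_{d-1}$ we have families of all faces of level less than $d$, hence of all strata of dimension at most $d$. Let $\cH_d\to\cH_{d-1}$ parametrize, for each face $\gamma$ of level $d$, a smooth connected divisor in $S_\gamma$ of the class of $\gamma$. This divisor must be transverse to the strata and meet $\partial S_\gamma$ in the prescribed faces of level $d-1$. The components of each $\Gamma_j\cap S$ must remain disjoint. Divisor classes make sense here, because the Picard groups are generated by boundary and exceptional divisors.

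The scheme $\cH=\cH_{n-1}$ is the \emph{parameter space of toric blow-ups}. Let $\cR$ be its component containing $X$, and let $\cR_d$ be the closure of the image of $\cR$ in $\cH_d$.

\begin{lemma}\label{lem:smooth}
The scheme $\cH$ is smooth, and every small deformation of $(X,E)$ occurs in it.
\end{lemma}

\begin{proof}
For an interior blow-up $p\colon X_j\to X_{j-1}$, a local computation gives
\[
Rp_*T_{X_j}(-\log E_j)=\ker\big(T_{X_{j-1}}(-\log E_{j-1})\to N_{\Gamma_j/D_j}\big).
\]
So deforming $(X_j,E_j)$ is the same as deforming $(X_{j-1},E_{j-1},\Gamma_j)$. The toric pair is rigid. Hence $\cH$ is smooth over the deformation space of $(X,E)$. That space is smooth by the logarithmic Bogomolov--Tian--Todorov theorem \cite{KKP,Ia}.
\end{proof}

\begin{lemma}\label{lem:tangent}
For $1\leq d\leq n-2$, the maps $T\cH\to T\cH_d$ and $T\cH_{d+1}\to T\cH_d$ have the same image.
\end{lemma}

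\begin{proof}
Identify $T_X(-\log E)$ with $\Omega_X^{n-1}(\log E)$, and let $W$ be the weight filtration. The quotient $\cT_k$ by $W_{n-k-1}$ is the sheaf of vector fields on the $k$-skeleton, that is, on the union of the $k$-dimensional strata. The spectral sequence of $W$ on the cohomology of $\Omega^{n-1}_X(\log E)$ degenerates at $E_2$ \cite[Corollaire 3.2.13]{De}. Consequently, a class in $H^1(\cT_k)$ that lifts to $H^1(\cT_{k+1})$ lifts to $H^1(\cT_n)=H^1(T_X(-\log E))$.

A vector $\xi\in T\cH_d$ defines a locally trivial deformation of the $(d+1)$-skeleton, hence a class in $H^1(\cT_{d+1})$. If $\xi$ lifts to $T\cH_{d+1}$, this class lifts to $H^1(\cT_{d+2})$. By Lemma \ref{lem:smooth}, it is then the class of a vector of $T\cH$. After subtracting that vector, we may assume that the deformation of the skeleton is trivial.

A trivialization descends through the blow-ups of the strata and identifies their centers. So $\xi$ is induced by a vector field on the $(d+1)$-skeleton of $X_0$. On $X_0$, the kernel of $\cT_n\to\cT_{d+1}$ has graded pieces $\Omega_S^{\dim S-1}$ with $S$ toric of dimension at least $3$. These have no $H^1$. The vector field therefore comes from the action of $T$, which lifts to $\cH$.
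\end{proof}

\subsection{The induction on the level}\label{sec:levels}
We prove the following statement by induction on $d$. The case $d=n-1$ is Theorem \ref{thmC}.
\begin{itemize}
\item[$(*_d)$] There is a dominant rational map from a torus to $\cR_d$ over which all faces of level at most $d$ have tame equations.
\end{itemize}

For a face $\gamma$ of level $d\geq2$, let $\widehat S_\gamma$ be obtained from $S_\gamma$ by blowing up, one after another, the strict transforms of the faces of level $d-1$ that make up $\gamma\cap\partial S_\gamma$. This is a toric blow-up, defined over $\cH_{d-1}$. The strict transform of $\gamma$ is isomorphic to $\gamma$ and disjoint from the boundary. Let $\cL_\gamma$ be its class. The divisors on $S_\gamma$ in the class of $\gamma$ with the prescribed boundary correspond to the sections of $\cL_\gamma$ that vanish nowhere on $\partial\widehat S_\gamma$.

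\smallskip
\emph{Level one.} The faces of level one are points of one-dimensional orbits, so $\cH_1$ is open in a torus $R$. Their equations $z-r$ are tame over any translate of a subtorus of $R$. This proves $(*_1)$ for $n=2$.

Let $n\geq3$, and let $\gamma$ have level two. The restriction of $\cL_\gamma$ to the boundary cycle lies in $\mathrm{Pic}^0=\CC^\star$. It defines a function $\phi_\gamma$ on $R$ that is a constant times a character. Since $\gamma$ is connected, the sheaf $\cL_\gamma(-\partial)=\cO(K+\gamma)$ has no higher cohomology. So where $\phi_\gamma=1$, a trivializing section on the boundary extends. Thus $\cH_2$ is smooth over $\bigcap_\gamma\{\phi_\gamma=1\}$. By Lemma \ref{lem:tangent}, $\cR_1$ is dense in a component of this intersection. That component is a translate of a subtorus, and $(*_1)$ follows.

\smallskip
\emph{Level $d\geq2$.} Let $B^\circ\to\cR_{d-1}$ be given by $(*_{d-1})$. For each face $\gamma$ of level $d$, apply Theorem \ref{thm:theta} to $\cL_\gamma$ on the tame family $\widehat S_\gamma$. The boundary is connected and $\cL_\gamma$ is trivial on it. By Corollary \ref{cor:theta}, exactly one element $\theta_\gamma$ of the theta basis is nonzero on the boundary. Denote the others by $\theta_i$, $i\in I_\gamma$. Then
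\begin{equation}\label{eq:interior}
(0,v)(\theta_i)>(0,v)(\theta_\gamma)\qquad\text{for }v\ne0,
\end{equation}
and the candidates for $\gamma$ have the equations
\begin{equation}\label{eq:face}
f_\gamma=\theta_\gamma+\sum_{i\in I_\gamma}a_i\theta_i.
\end{equation}
Let $A=B\times\A^k$ have the coordinates $a_i$, for all $\gamma$ together. After shrinking $B^\circ$, the scheme $A^\circ=B^\circ\times_{\cH_{d-1}}\cH_d$ is open in $A$. The $f_\gamma$ are tame over the torus $A^\star=B\times(\CC^\star)^k$. If $d=n-1$, this proves $(*_d)$.

Assume $d\leq n-2$. Let $P\subset A^\circ$ be a component of $B^\circ\times_{\cR_{d-1}}\cR_d$ dominating both factors. Choose a general point $a_0\in P$, and replace $X$ by a general point of $\cR$ over the image of $a_0$. Let $\Phi\cong\A^k$ be the fiber of $A\to B$ through $a_0$.

For each face $\delta$ of level $d+1$, we have the family $\widehat S_\delta$ over $A^\circ$, with constant boundary along $\Phi$. Let $\ob_\delta\colon T_{a_0}\Phi\to H^1(K_\delta)$ be its obstruction map. By generic smoothness, $P\to B$ is smooth at $a_0$, and each $\delta$ deforms over the germ $(P,a_0)$. Lemma \ref{lem:tangent} gives
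\begin{equation}\label{eq:tangent}
T_{a_0}(P\cap\Phi)=\bigcap_\delta\ker\ob_\delta.
\end{equation}

\subsection{Reflections}
A vector $\xi$ tangent to a fiber of $A^\circ\to B$ defines forms $\xi_\gamma=\mathrm{Res}_\gamma(\xi(f_\gamma)\,\Omega_{S_\gamma}/f_\gamma)\in H^0(K_\gamma)$. Here $\Omega_{S_\gamma}$ is the standard volume form of the torus of $S_\gamma$. We give these fibers the Hermitian metric $\|\xi\|^2=\sum_\gamma|\int_\gamma\xi_\gamma\wedge\bar\xi_\gamma|$.

\begin{proposition}\label{prop:reflection}
If $\ob_\delta\ne0$, there is a regular involution $\sigma=\sigma_\delta$ of $A$ over $B$ such that:
\begin{itemize}
\item[i)] $\sigma$ fixes $P$ pointwise, and $\ob_\delta\circ\, d\sigma=-\ob_\delta$;
\item[ii)] near $a_0$, it is an isometry on the fibers;
\item[iii)] if $g$ is an automorphism of $A$ over $B$ and all $g^*f_\gamma$ are tame over $A^\star$, then so are all $g^*\sigma^*f_\gamma$.
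\end{itemize}
\end{proposition}

\begin{proof}
Let $\cS$ be the family $\widehat S_\delta$, of relative dimension $e=d+1\geq3$. Its centers are distinct faces of level $d$. The map $\sigma$ will be the identity on the coordinates of the remaining faces, so we ignore these. Let $\psi\colon\cS\dashrightarrow\cS'$ be given by Proposition \ref{prop:flop}.

\smallskip
STEP I. \emph{Construction.} By Lemmas \ref{lem:deform} and \ref{lem:smooth}, the blow-downs of the central fiber $S$ extend to $\cS'$. They present it as a family of interior blow-ups of a locally trivial family of toric pairs. The map $\psi$ identifies the boundaries of $\cS$ and $\cS'$ compatibly with the blow-downs, since $\delta$ is disjoint from the boundary.

This trivializes the boundary of the toric family. The torus acts faithfully on the toric boundary and, as in the proof of Lemma \ref{lem:tangent}, is the identity component of its automorphism group. So the trivialization extends uniquely to the toric family. The centers of $\cS'$ now lie in the same boundary components as those of $\cS$, and they meet the deeper strata in the same faces. They have equations of the form \eqref{eq:face}. This defines a morphism $\sigma$ over $B$ near $a_0$, with $\sigma(a_0)=a_0$ and $\cS'=\sigma^*\cS$. Proposition \ref{prop:flop} iii) and iv) give i).

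\smallskip
STEP II. \emph{Isometry.} The blow-up formula gives an orthogonal decomposition $H^{e-1,1}(S_a)=\bigoplus H^0(K_\gamma)$ over the centers. On each summand, the intersection form is minus that of $\gamma$. Moving one center with the boundary fixed gives a class in the corresponding summand, because the blow-down stays constant. The local identification $R^1p_*T(-\partial)=K_\gamma$ shows that this class is $\xi_\gamma$, up to sign and a universal constant. So $\|\xi\|^2$ is a constant multiple of $|\int_{S_a}\kappa(\xi)\wedge\overline{\kappa(\xi)}|$.

Near a general $a$, choose a family of common resolutions $\widetilde S_a$ of $S_a$ and $S'_a$ that are isomorphisms near the boundary. The pullbacks of the two Kodaira--Spencer classes have the same image in $\mathrm{Gr}_F^{e-1}H^e(\widetilde S_a\setminus\partial)$, namely the Gauss--Manin derivative of the volume form. The space $H^{e-1,1}(\widetilde S_a)$ injects into this group, since the boundary components are rational and $e\geq3$. So the pullbacks agree, which proves ii).

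In particular, $\sigma$ is dominant. For general $a$, the composite $S_a\dashrightarrow S_{\sigma a}\dashrightarrow S_{\sigma^2a}$ is an isomorphism in codimension one. It acts trivially on divisor classes by Proposition \ref{prop:flop} ii). It is thus an isomorphism which preserves the exceptional divisors and is the identity on the boundary. Hence $\sigma^2=\mathrm{id}$.

\smallskip
STEP III. \emph{Tameness.} Pull everything back by $g$, so that $g^*\cS$ is a tame family over $A^\star$. Let $\gamma$ be a center, lying in the boundary component $D$. The total transform of the corresponding exceptional divisor of $g^*\cS'$ is the only member of its linear system on the generic fiber. The same holds for its transform on $g^*\cS$. By Theorem \ref{thm:theta}, this transform is defined by a tame polynomial $\theta$.

Its restriction to $D$ is the pullback of the new center. Hence, in $\CC(A)[T]$, the equation $g^*\sigma^*f_\gamma$ is a unit times the initial form of $\theta$ along $D$, times integer powers of the $g^*f_{\gamma'}$ for the centers $\gamma'$ in $D$. By Gauss's lemma, it is an element $\lambda\in\CC(A)^\star$ times a tame polynomial. By \eqref{eq:interior}, its coefficients at the vertices are those of $\theta_\gamma$. So $\lambda$ is a unit on $A^\star$, and iii) holds.

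\smallskip
STEP IV. \emph{Regularity.} Take $g=\mathrm{id}$. Then $\sigma^*f_\gamma$ is regular over $A^\star$. Applying \eqref{eq:indep} with $v=0$ to the valuation of a divisor of $A^\star$ shows that each $\sigma^*a_i$ is regular on $A^\star$.

Now fix a general $b\in B$. Over this point, \eqref{eq:indep} and \eqref{eq:interior} show that $v(f_\gamma)$ depends only on the numbers $\min(0,\val a_i)=\min(0,\val(a_i-1))$. So the $f_\gamma$ are also tame over the torus with coordinates $a_i-1$ in this fiber. The same argument shows that $\sigma$ is regular on that torus. Thus $\sigma$ is regular in codimension one on $A$, hence everywhere.
\end{proof}

\subsection{The fixed locus}
Let $G$ be the group generated by the $\sigma_\delta$. By Proposition \ref{prop:reflection} iii), $g^*f_\gamma$ is tame over $A^\star$ for all $g\in G$. Take a local section of $P\to B$ through $a_0$. The small metric balls around its points in the fibers form a relatively compact open set $O\subset A$, which is preserved by $G$.

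\begin{proposition}\label{prop:fixed}
The fixed locus $A^G$ is isomorphic over $B$ to some $B\times\A^{k'}$, in such a way that the $f_\gamma$ are tame over $B\times(\CC^\star)^{k'}$.
\end{proposition}

\begin{proof}
A point $x\in A(\KK)$ has a weight $\bw=(w,\alpha)$, where $w$ is its valuation in $B$ and $\alpha_i=\val a_i(x)\in\RR\cup\{\infty\}$. By \eqref{eq:indep},
\begin{equation}\label{eq:type}
v(f_\gamma(x))=\tau_\gamma(\bw)(v):=\min\Big((w,v)(\theta_\gamma),\ \min_{i\in I_\gamma}\big(\alpha_i+(w,v)(\theta_i)\big)\Big).
\end{equation}
Write $\tau=(\tau_\gamma)_\gamma$. The terms of this minimum have pairwise distinct slopes at a general $v$. We identify finite weights with monomial valuations of $\CC(A)$.

\smallskip
STEP I. Let $\Xi$ be the open set of finite weights such that, for each $i$, the $i$-th term is the unique minimum in \eqref{eq:type} for some $v$. Comparing slopes shows that a weight in $\Xi$ is the only weight with its values of $w$ and $\tau$.

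For any $\bw$, define $\overline\bw=(w,\bar\alpha)$ by
\[
\bar\alpha_i=\max_v\big(\tau_\gamma(\bw)(v)-(w,v)(\theta_i)\big)\leq\alpha_i .
\]
This is finite by \eqref{eq:interior}, and $\tau(\overline\bw)=\tau(\bw)$. We claim that $\overline\bw$ is a limit of weights in $\Xi$ with the same $w$. Decrease $\bar\alpha_1$ by $\epsilon_1>0$, so that the first term becomes the unique minimum on an open set. Apply the bar operation again. This changes each coordinate by at most $\epsilon_1$. By the distinctness of slopes, the first term remains the unique minimum somewhere. Repeating this for the other indices with $\epsilon_1\gg\epsilon_2\gg\cdots$ proves the claim.

\smallskip
STEP II. \emph{For $\bw\in\Xi$ and $g\in G$, the valuation $\nu=g_*\bw$ is monomial.}

Let $\bw'$ be the weight of $\nu$, so that $\nu\geq\bw'$ on $\CC[A]$. The polynomials $(g^{-1})^*f_\gamma$ are tame. By Lemma \ref{lem:tame}, the valuations $g^{-1}_*\bw'$ and $g^{-1}_*\nu=\bw$ have the same $\tau$. So $g^{-1}_*\bw'$ has weight $\bw$, and $g_*^{-1}\bw'\geq\bw$ on $\CC[A]$. This means $\bw'\geq\nu$. Hence $\nu=\bw'$.

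\smallskip
STEP III. Let $\widetilde\Xi$ be the union of the $G$-orbits of the generic weights in $\Xi$. It consists of generic weights. Fix $g\in G$. The monomials $m$ form a basis of $\CC[A]$, and so do the $g^*m$. On each of these bases, every $\nu\in\widetilde\Xi$ takes pairwise distinct values.

Some monomial $m'$ occurring in $g^*m$ involves $g^*m$ in its own expansion in the second basis. Then $\nu(g^*m)\leq\nu(m')\leq\nu(g^*m)$ for all $\nu\in\widetilde\Xi$. So $g^*m$ has the same leading term $\bar g(m)$ for all these weights. The map $\bar g$ is multiplicative and invertible, and it fixes $\CC[B]$. Therefore
\[
\bar g(a_i)=u_{g,i}\,a_{\pi_g(i)}
\]
for a permutation $\pi_g$ and units $u_{g,i}$ of $\CC[B]$.

Let $J_i$ be the span of the monomials $m$ with $\nu(m)>\nu(a_i)$ for all $\nu\in\widetilde\Xi$. Fix $(0,\alpha)\in\Xi$. By \eqref{eq:interior}, all $\alpha_j$ are negative. As $\Xi$ is open, a monomial in $J_i$ has value greater than $\alpha_i$ at this weight. So it involves only variables $a_j$ with $\alpha_j>\alpha_i$, with bounded exponents. Its exponent in $\Lambda$ is bounded too, because $\Xi$ contains weights with arbitrary $w$. Thus $J_i$ is finite-dimensional.

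If $\pi_g$ is trivial, then $g$ is triangular on the fibers, with diagonal entries $u_{g,i}$. Its differential along the fibers is unitary at the points of $P$ near $a_0$. So $|u_{g,i}|=1$ on an open subset of $B$, and $u_{g,i}$ is constant. It follows that, as $g$ ranges over $G$, there are only finitely many $u_{g,i}$ up to constants of modulus one.

\smallskip
STEP IV. Consider the finite-dimensional affine space of $\CC[B]$-algebra endomorphisms $\chi$ of $\CC[A]$ with $\chi(a_i)\in a_i+J_i$. They are triangular automorphisms, with inverses of the same form. The group $G$ acts affinely on this space by $\chi\mapsto g^*\circ\chi\circ\bar g^{-1}$. The orbit of the identity is bounded, since the functions $g^*\bar g^{-1}(a_i)$ are uniformly bounded on $O$. The centroid of its closed convex hull is a fixed point $\chi$. The coordinates $a'_i=\chi(a_i)$ satisfy
\[
g^*a'_i=u_{g,i}\,a'_{\pi_g(i)}.
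\]
For $g$ in the stabilizer of $i$, the units $u_{g,i}$ form a group, so they are constants by Step III. On $A^G$, the coordinates in an orbit of indices therefore either all vanish or are fixed unit multiples of one free coordinate. So $A^G\cong B\times\A^{k'}$, and each $a'_i$ restricts to zero or to a monomial.

Finally, let $x\in A(\KK)$ have weight $\bw$ in the coordinates $a$ and weight $\bw'$ in the coordinates $a'$. By Step I and continuity, $\overline\bw(a_i')=\bar\alpha_i$. Hence $\val a_i'(x)\geq\bar\alpha_i$, and $\tau(\bw')\geq\tau(\bw)$. By symmetry, equality holds. So for $x$ in $B\times(\CC^\star)^{k'}$, the value $v(f_\gamma(x))$ depends only on the valuation of $x$ in this torus. Lemma \ref{lem:tame} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
By Proposition \ref{prop:reflection} i), $P$ is contained in $A^G$, and $T_{a_0}(A^G\cap\Phi)$ is contained in every $\ker\ob_\delta$. By \eqref{eq:tangent}, $P$ and $A^G$ have the same dimension. So $P$ is dense in the irreducible variety $A^G$. Proposition \ref{prop:fixed} now gives $(*_d)$, and the induction is complete.
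\end{proof}

\section{The Hacking--Keel--Yu conjecture}\label{sec:HKY}

We now deduce Theorems \ref{thmA} and \ref{thmB}. In both cases of Theorem \ref{thmA}, the members of $Q$ satisfy $H^1(\cO_X)=H^2(\cO_X)=0$, so line bundles deform uniquely. Sections deform too, since $H^1(\Theta)=H^1(K_X+E+\Theta)=0$. The deformations of $(X,E)$ are unobstructed. Hence $Q$ is irreducible.

\subsection{Pairs with a toric model}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\cR$ be the component of the parameter space containing $X'$. By Lemma \ref{lem:smooth}, it contains all small deformations of $(X',E')$. By Lemma \ref{lem:deform} i), the morphism $X'\to X$ and the line bundle $\cO(\Theta)$ extend over an open subset of $\cR$. The divisor $\Theta$ extends by Kodaira vanishing for log canonical pairs. Its pullback to nearby toric blow-ups still contains no stratum. Pull this family back to the tame family given by Theorem \ref{thmC}, and apply Theorem \ref{thm:cover}.
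\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA} i)]
Let $X'\to X$ be a sequence of corner blow-ups with $X'$ a toric blow-up. The strata deform with $(X,E)$, so every small deformation of $(X,E)$ comes from one of $(X',E')$. Conversely, every small deformation of $(X',E')$ blows down to a smooth pair with the same boundary components. The closure in Theorem \ref{thmB} is therefore $\overline Q$.
\end{proof}

\subsection{Threefolds}
Let $(X,E)$ be a smooth log Calabi--Yau threefold. Let $(Y,E_Y)$ be a log Calabi--Yau threefold which is factorial, terminal, and a smooth pair near $E_Y$. Call a crepant birational map $\varphi\colon Y\dashrightarrow X$ \emph{good} if it is regular along the $1$-strata and has only finitely many points of indeterminacy on $E_Y$.

\begin{lemma}\label{lem:good}
A good map is a sequence of flops away from the boundary, followed by a morphism.
\end{lemma}

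\begin{proof}
A divisor on $X$ has log discrepancy at most $1$ for $(Y,E_Y)$. If it were exceptional over $Y$, its center would be a curve in $E_Y$ or a point of a $1$-stratum. But $\varphi$ is regular at the generic point of such a center. So $\varphi^{-1}$ contracts no divisor.

Let $H$ be the transform on $Y$ of a general very ample divisor on $X$. Run the minimal model program for $K_Y+E_Y+tH\sim_\QQ tH$, with $0<t\ll1$. The contracted curves lie in the base locus of $|H|$. So the contractions are small, and these curves are not contained in $E_Y$. A Gorenstein terminal threefold has no $K$-negative small contraction \cite{Cu}. Hence the curves are disjoint from $E_Y$, and every step is a flop. On the last model $H$ is nef. The negativity lemma then shows that the map to $X$ is a morphism.
\end{proof}

\begin{lemma}\label{lem:model}
If $(X,E)$ is crepant birational to a toric pair, there is a good map $Y\dashrightarrow X$, where $Y$ is the central fiber of an admissible family whose general fiber is a toric blow-up.
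\end{lemma}

\begin{proof}
The map from the torus to $X\subset\PP^N$ is given by Laurent polynomials. Choose a smooth projective toric threefold whose fan refines the normal fan of the Newton polytope of their general linear combination. The map is then regular at the fixed points. So it has finitely many points of indeterminacy on the $1$-strata.

Let $p\in D\cap D'$ be one of them. Choose a smooth curve in $D$ through $p$, transverse to $\partial D$. Take local coordinates with $D=\{x=0\}$ and $D'=\{y=0\}$, in which the curve is $\{x=h=0\}$. Blow up this curve. Next blow up the exceptional curve created in $D'$, then the one created in $D$, and so on. All these are interior blow-ups. After $2k$ steps, the new point of the $1$-stratum has coordinates $x',y',h$ with $x=x'h^k$ and $y=y'h^k$.

Take for $k$ the least order of vanishing at $p$ of the linear system restricted to $D\cap D'$. Then all its members become divisible by $h^k$, and one of the quotients is a unit. So the map becomes regular at this point. Interior blow-ups induce isomorphisms of the $1$-strata, so we can treat all the points $p$ in turn.

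The remaining curves of indeterminacy in the boundary are disjoint from the $1$-strata. Blow up such an irreducible curve $\Gamma\subset D$, which may be singular. The blow-up has a local equation $xs=ft$, where $f$ is a reduced equation of $\Gamma$ in $D$. It is smooth along the new boundary, which is isomorphic to the old one. Its new singularities are isolated of type $cA$, hence terminal. It is factorial, since the exceptional divisor is irreducible and Cartier. The restriction to $D$ of the moving linear system remains effective and decreases by a positive multiple of $\Gamma$. So after finitely many such steps we reach a good map $Y\dashrightarrow X$.

If $\Gamma$ is singular, then $\cO_\Gamma(\Gamma)=\omega_\Gamma$ is globally generated. Since $H^1(\cO_D)=0$, the system $|\Gamma|$ has no base points. Moving each singular center in its linear system gives the required family. The class group of $Y$ is generated by boundary and exceptional divisors, and these extend.
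\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA} ii)]
Suppose first that $(X,E,\Theta)\in Q$ receives a good map from a toric blow-up $Y$. Let $\cR$ be the component of the parameter space containing $Y$. By Lemmas \ref{lem:good} and \ref{lem:deform}, the map extends over an open subset of $\cR$ to a birational contraction onto a deformation of $X$. The components of $E$ and the class of $\Theta$ extend, as pushforwards of divisors on the family of toric blow-ups. By Theorems \ref{thmC} and \ref{thm:cover}, the triple lies in a closed subset $\cM\subset\overline Q$ that is a finite image of a projective toric variety. This subset is determined by $\cR$ and a divisor class on $Y$. So there are only countably many such subsets.

Now let $(X,E,\Theta)$ be very general in $Q$, and take the family given by Lemma \ref{lem:model}. By the same two lemmas, the good map extends over this family, and the extension is regular along the boundary. So our triple lies in an irreducible family of triples whose general member receives a good map from a toric blow-up. By countability, this family lies in a single $\cM$, and hence so does our triple.

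The countably many closed sets $\cM$ thus contain a very general point of the irreducible variety $\overline Q$. One of them is equal to $\overline Q$.
\end{proof}

\end{document}
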